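\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{S}^1}
\newcommand{\p}{\partial}
\newcommand{\g}{\gamma}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The growth of closed geodesics on surfaces of finite area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how slowly the number $N(L)$ of families of prime closed geodesics of length at most $L$ can grow on a complete noncompact surface of finite area. With no hypothesis on the curvature, $N(L)/(L\log L)^2\to\infty$ and $\int^\infty L\log L\,dL/N(L)<\infty$. The integral test is sharp on the plane, the cylinder and the M\"obius band.

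\noindent\textit{Key words and phrases:} Closed geodesics; finite area; curve shortening.
\end{abstract}

\maketitle

\section{Introduction.}

Every closed Riemannian surface has infinitely many closed geodesics. The last case, the sphere, was settled by Bangert \cite{B2} and Franks \cite{F}. Hingston \cite{H} showed that on a sphere their number grows with the length at least like the prime numbers, and Albach \cite{Al} has raised the growth exponent to $2$.

A complete noncompact surface may have no closed geodesic. The following theorem of Bangert, which completed work of Thorbergsson \cite{T}, shows that finite area can replace compactness.

\begin{theorem}[\cite{B1}]\label{t:bangert}
Every complete noncompact Riemannian surface of finite area has infinitely many geometrically distinct closed geodesics.
\end{theorem}

The difficult cases are the plane, the cylinder and the M\"obius band, where minimizing length in homotopy classes is not enough. Allais and Soethe \cite{AS} extended Bangert's method to other planes and cylinders, and Beach and Rotman \cite{BR} estimated the length of the shortest closed geodesic. These results leave open the quantitative problem: what is the least possible rate of growth in Theorem \ref{t:bangert}? We know of no earlier bound which is even quadratic for all these surfaces.

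We solve this problem here. Let $N(L)$ be the number of prime closed geodesics of length at most $L$, where a continuous family counts only once. Theorem \ref{t:growth} says that every surface in Theorem \ref{t:bangert} satisfies
$$
\lim_{L\to\infty}\frac{N(L)}{L^2\log^2L}=\infty
\qquad\text{and}\qquad
\int^\infty\frac{L\log L}{N(L)}\,dL<\infty .
$$
The same is then true of the number of geometrically distinct closed geodesics. So an end of finite area forces faster growth than that of a flat torus. Theorem \ref{t:sharp} shows that, among regular rates of growth for $N$, the integral test is the only restriction. For instance, there is a surface with
$$
N(L)=O\big(L^2(\log L)^2(\log\log L)^{\lambda}\big)
$$
if and only if $\lambda>1$.

The geodesics come from Theorem \ref{t:satellite}. They turn $q$ times and cross a simple closed geodesic $2p$ times. Each dyadic scale of distance in an end provides about $L^2/m$ admissible pairs $(p,q)$, where $m$ is the area at that scale. There are about $\log L$ scales and their areas are summable, which explains the two logarithms.

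The use of high iterates of short curves in the ends goes back to \cite{B1}. Geodesics with a prescribed $(p,q)$ pattern were found on closed surfaces by Angenent \cite{A3} with the curve shortening flow, and we follow his approach. His theorem depends on the rotation number of the simple geodesic and gives no bound for the length, so it cannot be applied directly. Our min-max argument needs no rotation number, but in the plane it requires following small loops through self-tangencies. The length bound rests on an alternative, Proposition \ref{p:alternative}: either the ends can be swept by short arcs, or minimizing geodesics in a three-holed sphere already give exponential growth. For related sweepouts of discs see \cite{LNR}, and for related forcing results see \cite{DM}.

Section 2 collects definitions and known facts. Section 3 contains the lemmas on curve shortening and on the geometry of the ends. The three theorems are stated and proved in Section 4.

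\smallskip

\noindent{\bf Notations.} Surfaces are connected and metrics are smooth. We write $\TT=\RR/\ZZ$, $\ell(c)$ for the length of a curve $c$, $\kappa$ for its geodesic curvature, and $K$ for the Gaussian curvature. Positive constants $C$ may depend on the surface and change from line to line.

\section{Background on curves in surfaces.}

Closed curves are regarded as $1$-periodic maps of $\RR$. A closed geodesic is \emph{prime} if it is not a multiple cover, and \emph{minimizing} if it is shortest in its free homotopy class.

\begin{definition}
Two closed geodesics of $S$ are \emph{equivalent} if, up to orientation, they are joined by a $C^1$-continuous path of closed geodesics of the same length. We denote by $N(L)\in[0,\infty]$ the number of equivalence classes which contain a prime closed geodesic of length at most $L$. We say that $S$ has \emph{exponential growth} if $N(L)\ge e^{L/C}$ for all large $L$.
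\end{definition}

\begin{definition}
A \emph{loop} of an immersed curve $c$ is its restriction to an interval $[\theta,\theta']$ with $\theta<\theta'$ and $c(\theta)=c(\theta')$. The loop is \emph{simple} if $c$ is injective on $[\theta,\theta')$.

Let $c$ lie in a plane or cylinder $Y$. A \emph{lobe of $c$ in $Y$} is a disc bounded by a simple loop of a lift of $c$ to the universal cover of $Y$.
\end{definition}

Every loop contains a simple one. Hence $c$ has a lobe in $Y$ if and only if it has a loop which is contractible in $Y$.

\begin{definition}
Fix a positive orthonormal frame on an oriented Riemannian plane. The \emph{turning} of an immersed arc is the increase along it of the angle from the first vector of the frame to the tangent. An immersed closed curve is \emph{positive} if each of its loops has turning greater than $\pi$.

The \emph{index} of an immersed closed curve is its turning divided by $2\pi$ in a plane, and its class in $\pi_1\cong\ZZ$ in a cylinder.
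\end{definition}

A \emph{solution} is a maximal family $c_t$, $0\le t<T$, of immersed closed curves moving by curve shortening, $\p_tc=\kappa\mathbf n$. The facts we need are due to Grayson \cite{G}, Angenent \cite{A1,A2} and Oaks \cite{O}. See also \cite[Section 3 and Lemma 5.3]{A3} and \cite[Section 2]{AM}.

\begin{theorem}\label{t:flow}
On a closed Riemannian surface the following hold.

$(1)$ Each smooth immersed closed curve starts a unique solution. The resulting semiflow is continuous and has open domain. Moreover $\frac{d}{dt}\ell(c_t)=-\int\kappa^2ds$ and $\p_t\kappa=\kappa_{ss}+\kappa^3+K\kappa$.

$(2)$ Every solution is a cover, possibly of degree one, of a solution which has finitely many self-intersections at each $t>0$. These are transversal except at a discrete set of times. Loops are not created: a loop at a time $t>0$ is a limit, as $t'\uparrow t$, of loops at time $t'$. If two different branches are tangent at a time $t>0$, then at slightly earlier times they cross at least twice near that point.

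$(3)$ Disjoint solutions remain disjoint. If $\g$ is a separating simple closed geodesic, the number of times that $c_t$ passes from one side of $\g$ to the other does not increase. A solution lying in one closed side of $\g$, and not contained in $\g$, moves at once into the open side.

$(4)$ If $T<\infty$, then at times close to $T$ the solution has simple loops bounding discs of arbitrarily small area. A simple curve remains simple, and shrinks to a point if $T<\infty$.
\end{theorem}

\begin{remark}\label{r:truncate}
To use this theorem on a plane or cylinder we \emph{truncate}: we change the metric outside a large compact set so that the ends become flat half-cylinders. Then $|K|$ is bounded. By $(3)$, each solution stays in a compact subsurface with geodesic boundary, whose double is a closed surface.
\end{remark}

We also use the existence of minimizing geodesics in the following form, and the classical theorem of Sturm and Hurwitz.

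\begin{theorem}[{\cite[Lemmas 3.1 and 3.3]{PRT}}]\label{t:min}
Let $Y$ be a complete surface whose boundary, if any, consists of simple closed geodesics. A nontrivial free homotopy class which has a minimizing sequence in a compact set contains a minimizing closed geodesic.
\end{theorem}

\begin{theorem}\label{t:SH}
A nonzero continuous function on $\TT$ which is orthogonal to all trigonometric polynomials of degree less than $p$ changes sign at least $2p$ times.
\end{theorem}

\section{Technical results.}

\begin{lemma}\label{l:short}
Let $S$ be a complete plane or cylinder. Let $X,X'\subset S$ be connected, with $X$ compact and $\dist(X,X')\ge2r$. Put $\Omega=\{r<\dist(X,\cdot)<2r\}$. Then some smooth simple closed curve in $\Omega$, of length at most $2\area(\Omega)/r$, separates $X$ from $X'$.
\end{lemma}

\begin{proof}
Approximate $\dist(X,\cdot)$ uniformly by a smooth function with gradient of norm at most $3/2$. By the coarea formula, some regular level in $\Omega$ separates $X$ from $X'$ and satisfies the length bound. Since $S$ embeds in the sphere, one component of the level already separates them.
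\end{proof}

\begin{lemma}\label{l:limit}
Let $c^n_t$ be solutions defined for $0\le t\le n$, contained in a fixed compact set and of length at most $L$. Then there are $t_n\in[0,n]$ such that a subsequence of $c^n_{t_n}$, parametrized with constant speed, converges in $C^1$ to a closed geodesic. If the curves are simple, the limit covers a simple closed geodesic.
\end{lemma}

\begin{proof}
Choose $t_n$ with $\int\kappa^2ds\le L/n$, so that $\int|\kappa|\,ds\to0$. The lengths are bounded below, because a very short closed curve has $\int|\kappa|\,ds\ge\pi$. The curves solve the geodesic equation with an error tending to zero in $L^1$, and this gives the convergence. A $C^1$ limit of simple curves has no transversal self-intersection.
\end{proof}

The next lemma is essentially contained in \cite{B1}. We give a proof by curve shortening.

\begin{lemma}\label{l:simple}
A complete plane of finite area has a simple closed geodesic. A complete cylinder of finite area has a noncontractible one.
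\end{lemma}

\begin{proof}
Fix a smooth simple closed curve $\eta$, noncontractible in the case of the cylinder. It bounds a closed half-cylinder around each end. Say that a curve \emph{surrounds} the end if it lies in this half-cylinder and is not contractible there. Surrounding curves which meet $\eta$ have length at least some $s>0$. By Lemma \ref{l:short}, each end is surrounded by a simple curve of length less than $s$. Let $X$ be the compact region bounded by these one or two short curves.

Fix an end $e$. Take an isotopy $c^u$, $0\le u\le1$, of simple closed curves such that $c^0$ and $c^1$ miss $X$, $c^1$ surrounds $e$, and $c^0$ does not. Truncate away from the isotopy, at distance more than $\max_u\ell(c^u)+s$ from $X$.

Under the flow the short curves cannot reach $\eta$, so they exist for all time. Using them as barriers, we see that a solution which misses $X$ at some time never meets $\eta$ afterwards. Let $U_1$ be the set of $u$ whose solution, at some time, misses $X$ and surrounds $e$. Let $U_0$ be the set of $u$ whose solution either shrinks to a point or, at some time, misses $X$ without surrounding $e$. These sets are disjoint and nonempty. They are open, since by Gauss--Bonnet a simple curve bounding a disc of small area disappears in finite time.

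Hence some $u$ belongs to neither. Its solution exists for all time and always meets $X$. Lemma \ref{l:limit} gives the geodesic, which lies where the metric was not changed.
\end{proof}

In the next two lemmas $S$ is a truncated plane with $|K|\le K_0$.

\begin{lemma}\label{l:positive}
If $c_0$ is positive, then so is $c_t$ for every $t<T$.
\end{lemma}

\begin{proof}
It is enough to test positivity on loops with $\theta'-\theta\le1$, so it is an open condition in $C^1$. Suppose that it fails for the first time at $t>0$. Since loops are not created, some loop of $c_t$ has turning exactly $\pi$. The two branches at its base point are then tangent, with opposite directions. Slightly earlier they have two consecutive transversal crossings nearby. These have opposite signs, so one of them gives a loop with turning less than $\pi$, a contradiction.
\end{proof}

The area computation below is that of \cite[Lemma 5.4]{A3}, where self-tangencies are excluded. Positivity lets us admit them.

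\begin{lemma}\label{l:lobe}
Let $Y$ be $S$ or the exterior of a simple closed geodesic. Let $c_t$ be a positive solution such that, at some $t_0>0$, the curve $c_{t_0}$ lies in $Y$ and has a lobe in $Y$. Denote by $A(t)$ the least area of a lobe of $c_t$ in $Y$.

$(1)$ The curve $c_t$ has a lobe in $Y$ for every $t\in[t_0,T)$.

$(2)$ If $K_0A(t_0)<\pi/2$, then $T<\infty$.

$(3)$ Given $\e>0$, every curve sufficiently $C^1$-close to $c_{t_0}$ has a lobe in $Y$ of area less than $A(t_0)+\e$.
\end{lemma}

\begin{proof}
The solution stays in $Y$, and we work with its lift. At each time there are finitely many lobes up to deck transformations. If a lobe has interior angle $\alpha\in[0,2\pi]$ at its base point, its loop has turning $\pm(\pi+\alpha)$ by Hopf's Umlaufsatz. By positivity, the lobe lies on the left of its loop and $\alpha>0$.

\emph{Step 1. If $t_n\uparrow t<T$ and each $c_{t_n}$ has a lobe, then so does $c_t$, and $A(t)\le\liminf A(t_n)$.}

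Take loops bounding the smallest lobes. Their parameter intervals have lengths bounded above and below, since the lifts are uniformly immersed and are either periodic or uniformly proper. After passing to a subsequence they converge to a loop $[\theta,\theta']$ of $c_t$. Loops are not created, so the lift of $c_t$ is injective on $(\theta,\theta')$. Thus the limit is a simple loop, or two simple loops with the same base point. Each has its disc on the left. Comparing winding numbers, the areas of these discs add up to $\lim A(t_n)$.

\emph{Step 2. If $c_t$ has a lobe, then $(3)$ holds at time $t$, and the upper right derivative of $A$ at $t$ is at most $-\pi+K_0A(t)$.}

Let $D$ be a smallest lobe, with loop $[\theta,\theta']$. Suppose first that the whole lift runs along $\p D$. Then the derivative bound is the Gauss--Bonnet formula, and any nearby curve has a lobe in a small neighborhood of $D$.

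Otherwise the base point is an isolated intersection of two branches. The lift does not enter the interior of $D$ just after $\theta'$. If it did, we could follow it until it first met the part already traced from $\theta$, and we would obtain a lobe strictly contained in $D$. In the same way, it does not come from the interior of $D$ just before $\theta$. In particular $0<\alpha\le\pi$.

Choose coordinates $(x,y)$ centered at the base point in which the branches at $\theta$ and $\theta'$ are graphs $y=f_1(x)$ and $y=f_2(x)$, both traversed with $x$ increasing. Then $D$ lies above $f_2$ for $x\le0$ and above $f_1$ for $x\ge0$. By the previous paragraph, $f_1-f_2$ has the sign of $x$ on some interval $[-\delta,\delta]$.

Now take a nearby curve, with graphs $\tilde f_1,\tilde f_2$. For $|\xi|\le\delta$, close up the corresponding arc with the vertical segment at $x=\xi$, and let $a(\xi)$ be the enclosed area. The derivative $a'(\xi)$ has the sign of $\tilde f_1(\xi)-\tilde f_2(\xi)$. So $a$ attains its minimum at an interior point, where the graphs meet. This gives a lobe of area at most $a(0)$, and proves $(3)$. When the nearby curves are those of the solution, the time derivative of $a(0)$ at $t$ is
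$$
-\int_{\p D}\kappa\,ds=-(\pi+\alpha)+\int_DK\le-\pi+K_0A(t).
$$

The two steps give $(1)$. Under the hypothesis of $(2)$ they give $A(t)\le A(t_0)-\pi(t-t_0)/2$ on $[t_0,T)$, so $T$ is finite.
\end{proof}

We turn to the geometry of the ends, starting with two sources of exponential growth.

\begin{lemma}\label{l:exp}
Let $S$ be a complete noncompact surface. Let $Y\subseteq S$ be a subsurface, closed as a subset, whose boundary consists of finitely many closed geodesics or is empty. If $\pi_1(Y)$ is not abelian, then $S$ has exponential growth.
\end{lemma}

\begin{proof}
Choose a compact incompressible subsurface $W\subset Y$ with nonabelian free fundamental group. Consider the conjugacy classes of $\pi_1(W)$ which are neither proper powers nor peripheral. The number of those represented by curves of length at most $L$ grows exponentially. Their elements fix a single vertex of the Bass--Serre tree of the splitting of $\pi_1(Y)$ along $\p W$. Hence in $Y$ these classes remain distinct, are not proper powers, and have no representative disjoint from $W$ or contained in $\p Y$.

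By Theorem \ref{t:min}, each contains a minimizing closed geodesic, which is prime. A closed geodesic in $Y$ which touches $\p Y$ is contained in $\p Y$. So a path of closed geodesics starting at one of ours stays in the interior of $Y$, and in the same class. Thus at most two classes give equivalent geodesics.
\end{proof}

For the rest of this section, $S$ is a complete plane or cylinder of finite area and $\g$ is given by Lemma \ref{l:simple}. Let $E$ be a closed half-cylinder bounded by $\g$. By completeness there is a geodesic ray $\s$ in $E$ with $\dist(\g,\s(r))=r$ for all $r\ge0$.

\begin{lemma}\label{l:finger}
Suppose that $S$ does not have exponential growth. Then:

$(1)$ No simple closed geodesic bounds a disc in $E$.

$(2)$ The function $\dist(\cdot,\g\cup\s)$ is bounded on $E$.
\end{lemma}

\begin{proof}
If $(1)$ fails, remove the open disc from $E$ and apply Lemma \ref{l:exp}.

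Put $r=3+2\area(S)$, and suppose that $x\in E$ satisfies $\dist(x,\g\cup\s)>2r$. The set $E\setminus(\g\cup\s)$ is an open disc. So Lemma \ref{l:short} gives a disc $\Delta\subset E$ containing the ball $B(x,3)$, with $\ell(\p\Delta)<1$.

Let $\Pi:Y\to E$ be a double cover branched over $x$. Pull back the metric and smooth it inside $\Pi^{-1}(B(x,1))$. The surface $Y$ has geodesic boundary and Euler characteristic $-1$. As in Lemma \ref{l:exp}, it has exponentially many prime minimizing closed geodesics in distinct nonperipheral classes.

No minimizing closed geodesic of $Y$ meets $\Pi^{-1}(B(x,2))$. Otherwise it would contain an arc of length greater than $2$ in the disc $\Pi^{-1}(\Delta)$, with endpoints on the boundary. That arc is homotopic to a boundary arc of length less than $1$.

Therefore these geodesics project to closed geodesics of $S$. Consider a path of closed geodesics of constant length starting at such a projection. As long as it stays in $E\setminus B(x,1)$, it lifts to a path of minimizing geodesics. These avoid $\p Y$ and $\Pi^{-1}(B(x,2))$, so by continuity the whole path lifts. It follows that if two projections cover equivalent prime geodesics, then their classes in $Y$ agree up to orientation and the deck transformation. So $S$ has exponential growth, contrary to the hypothesis.
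\end{proof}

The next lemma reduces the construction of a foliation by short arcs to the construction of finitely many arcs.

\begin{lemma}\label{l:conformal}
For every compact Riemannian annulus $R$ there is $\e>0$ with the following property. Suppose that finitely many disjoint smooth arcs, of length at most $W$ with $W\ge1$, join the two boundary circles and cut $R$ into quadrilaterals of area less than $\e$. Then there is a diffeomorphism $H:\TT\times[0,1]\to R$ with $\ell(H(x,\cdot))\le20W$ for all $x$.
\end{lemma}

\begin{proof}
Changing lengths by a factor at most $2$, make the metric a product near $\p R$. Make the arcs straight and orthogonal to $\p R$ near their ends, keeping their new lengths at most $3W$. The double of $R$ is a smooth torus which does not depend on the arcs. On it $|K|\le K_0$ for some $K_0>0$, and $\ell(\p\Omega)^2\ge I\area(\Omega)$ for some $I>0$ and all domains $\Omega$ of small area.

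Each quadrilateral doubles to an annulus $G$ of area less than $9\e$. Solve $\Delta w=K$ in $G$ with $w=0$ on $\p G$, and let $\mu(s)=\area\{w>s\}$. For almost every $s\in(0,\max w)$,
$$
I\mu(s)\le\ell(\{w=s\})^2\le\int_{w=s}|\nabla w|\int_{w=s}|\nabla w|^{-1}\le-K_0\,\mu(s)\mu'(s).
$$
Hence $\max w\le9K_0\e/I$, and the same holds for $-w$. For small $\e$ we get $|w|\le1$.

Multiplying the metric of $G$ by $e^{2w}$ makes it flat. In conformal coordinates $[0,a]\times\TT$, this flat metric is $e^{2u}(dx^2+dy^2)$ with $u$ harmonic. Since $e^u$ is subharmonic, the flat length $\int e^u\,dy$ of a circle $x=\text{const}$ is convex in $x$. So it is at most $6W$. The reflection of the double preserves $x$. Thus the halves of these circles foliate the quadrilateral, and have length at most $6eW<17W$ in the original metric.

Parametrize all these arcs with constant speed. We obtain a homeomorphism $H:\TT\times[0,1]\to R$ which is a diffeomorphism on each of finitely many closed vertical strips, and whose $y$-derivatives are continuous. Write $H$ in fixed product coordinates on $R$ and mollify it in $x$. This changes $\p_yH$ by a uniformly small amount. It keeps the Jacobian nonzero, because the two one-sided values of $\p_xH$ lie on the same side of $\p_yH$. The result is a local diffeomorphism of degree one which preserves the boundary, hence a diffeomorphism.
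\end{proof}

\begin{definition}
A \emph{band} around $\g$ is a smooth embedding $H:\TT\times[-1,1]\to S$ such that $H(\cdot,0)$ parametrizes $\g$. Its \emph{perimeter} is $\ell(H(\cdot,1))+\ell(H(\cdot,-1))$, and its \emph{height} is $\max_x\ell(H(x,\cdot))$.
\end{definition}

\begin{prop}\label{p:alternative}
Put $m_k=\area\{2^k<\dist(\g,\cdot)<2^{k+1}\}$. At least one of the following holds.

$(1)$ The surface $S$ has exponential growth.

$(2)$ There is $C_1$ such that, for every large $k$, some band around $\g$ has perimeter at most $4m_k2^{-k}$ and height at most $C_12^k$.
\end{prop}

\begin{proof}
Assume that $(1)$ fails. We construct the half of the band which lies in $E$. All constants are independent of $k$.

\emph{A convex quadrilateral.} By Lemma \ref{l:short}, there is a noncontractible curve in $E$ of length at most $2m_k2^{-k}$ through a point $\s(r)$ with $2^k<r<2^{k+1}$. Let $\alpha_0$ be a shortest noncontractible loop in $E$ based at $\s(r)$. It is a simple geodesic loop, and for large $k$ it misses $\g$. It meets $\s$ only at its base point. Otherwise we could replace one of its two arcs by a segment of $\s$ and round a corner, obtaining a shorter noncontractible loop.

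Cut the annulus between $\g$ and $\alpha_0$ along $\s$. Since $\s$ crosses $\alpha_0$ at $\s(r)$, we obtain a geodesic quadrilateral $Q_0$ with all angles less than $\pi$ and perimeter at most $C2^k$. Round its corners convexly and apply curve shortening for a short time. This gives a disc $D$ in the interior of $Q_0$, whose boundary is close to $\p Q_0$ and has $\kappa>0$.

Next round the corner of $\alpha_0$, away from $D$ and without increasing its length. Let $R$ be the smooth annulus between $\g$ and the new curve, and let $Q$ be $R$ cut along $\s$. Denote by $\s_0$ one of the two copies of $\s$ in $\p Q$.

\emph{Nested discs.} Under the flow, $\p D$ keeps $\kappa>0$ and so moves inwards. By Lemmas \ref{l:limit} and \ref{l:finger}(1) it cannot exist for all time. Hence it shrinks to a point $x_0$, and its positions foliate $D\setminus\{x_0\}$ by strictly convex curves of length at most $C2^k$.

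Let $\tau$ be a shortest path in $D$ from $x_0$ to a point of $\p D$ next to the midpoint of $\s_0$. By Lemma \ref{l:finger}(2), $\ell(\tau)\le C+\ell(\p D)$. The path $\tau$ is a geodesic, so it cannot touch a strictly convex curve from inside. Therefore it meets each curve of the foliation exactly once.

Prolong $\tau$ to $\s_0$ by a short segment. The ring $Q\setminus D$ is a thin collar of $\p Q$. We extend the foliation over its interior by smooth closed curves of length at most $C2^k$, each meeting $\tau$ once.

\emph{Arcs.} Let $\e$ be given by Lemma \ref{l:conformal} for $R$. Choose discs $D_1\subset\dots\subset D_n$, $n\ge2$, bounded by curves of the foliation, such that $D_1$, $Q\setminus D_n$ and all $D_{i+1}\setminus D_i$ have area less than $\e/4$. The sets $\s_0\cup\tau\cup D_i$ are contractible. Take very thin regular neighborhoods of them in $Q$, each contained in the relative interior of the next. Their frontiers are disjoint smooth arcs joining the boundary circles of $R$, of length at most
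$$
\ell(\s_0)+2\ell(\tau)+\ell(\p D_i)+1\le C2^k.
$$
They cut $R$ into quadrilaterals of area less than $\e$. Lemma \ref{l:conformal} now gives the half of the band in $E$.

In a cylinder we repeat the construction in the other end. In a plane we fix polar coordinates on the disc bounded by $\g$, and remove a coordinate disc of perimeter less than $2m_k2^{-k}$. Finally we reparametrize $x$ so that the two halves agree on $\g$, and smooth their union in a thin collar of $\g$. This changes the height by an arbitrarily small amount.
\end{proof}

\section{The main results.}

The first theorem does not require finite area.

\begin{theorem}\label{t:satellite}
Let $S$ be a complete plane or cylinder and $\g$ a simple closed geodesic, noncontractible in the case of the cylinder. Let $H$ be a band around $\g$ with perimeter $a$ and height $b$. Let $p\ge2$ and $q\ge1$ be coprime integers with
$$
L:=qa+2pb+1<q\,\ell(\g).
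$$
Then $S$ has a prime closed geodesic of index $q$ and length at most $L$ which crosses $\g$ exactly $2p$ times. Every equivalent geodesic has index $\pm q$ and crosses $\g$ exactly $2p$ times.
\end{theorem}

\begin{proof}
Let $S_+$ and $S_-$ be the components of $S\setminus\g$, with $S_+$ unbounded. We may assume that $H(\cdot,0)$ has index $1$ and that $H(x,y)\in S_+$ for $y>0$. Truncate at distance more than $L$ from the band. This does not affect closed geodesics of length at most $L$ which meet $\g$. By the hypothesis on $L$,
\begin{equation}\label{e:not}
\text{no immersed closed curve of index $q$ and length at most $L$ lies in $\g$.}
\end{equation}

\emph{Step 1. A family of curves.} Let $V$ be the space of real trigonometric polynomials on $\TT$ of mean zero and degree less than $p$. Set
$$
B=\{P=\lambda+w+\mu\cos2\pi p\theta:\ \lambda\in\RR,\ w\in V,\ \mu\ge0,\ \|P\|_{L^2}=1\}.
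$$
This is a closed ball whose boundary $\p B$ is the unit sphere of $\RR\oplus V$. For a large constant $M$ define
$$
c^P(\theta)=H\big(q\theta,\,y(\theta)\big),\qquad y(\theta)=\tanh(MP(\theta)).
$$
These curves are immersed and have index $q$. Their lengths satisfy
$$
\ell(c^P)\le q\int_0^1|\p_xH(q\theta,y)|\,d\theta+\int_0^1|\p_yH(q\theta,y)|\,|y'|\,d\theta .
$$
As $M\to\infty$, the measure of $\{|P|\le M^{-1/2}\}$ tends to zero uniformly on the compact set $B$, and outside this set $|y|\to1$ uniformly. So the first term is at most $qa+o(1)$. The circle splits into at most $2p$ intervals on which $P$ is monotone. On each of them, all but $o(1)$ of the variation of $y$ takes place in a subinterval of length $o(1)$. So each contributes at most $b+o(1)$ to the second term. Fix $M$ such that $\ell(c^P)\le L$ for all $P\in B$.

Every loop of $c^P$ winds $j\ge1$ times around the band. In the cylinder, then, $c^P$ has no lobe. By Theorem \ref{t:flow}(2) and (4), its solution $c^P_t$ never has one and exists for all time.

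In the plane, $c^P$ is positive. Indeed, let $\xi$ be the unit field on the band which is orthogonal to $\p_yH$ and satisfies $\langle\xi,\p_xH\rangle>0$. Along a loop, $\xi$ turns by $2\pi j$, and the tangent of $c^P$ makes an angle less than $\pi/2$ with $\xi$. So the turning exceeds $2\pi j-\pi$. By Lemma \ref{l:positive}, all the curves $c_t^P$ are positive.

\emph{Step 2. Curves which neither escape nor collapse.} Let $U$ be the set of $P\in B$ such that, for some $t$, the curve $c^P_t$ lies in $S_+$ and has no lobe in $S_+$. This is an open condition. By Theorem \ref{t:flow} it persists at later times, and such a solution exists for all time. The constant $1$ belongs to $U$, and the constant $-1$ does not belong to $\overline U$.

Let $Z=\overline U\setminus U$, a nonempty compact set. We claim that for $P\in Z$ the solution exists for all time and always meets both $S_+$ and $S_-$.

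Suppose that it exists only for a finite time. Then $S$ is a plane, and at some positive time the curve has a lobe in $S$ of very small area. By Lemma \ref{l:lobe}(3) and (2), all nearby solutions also have finite lifetime. This contradicts $P\in\overline U$.

Suppose next that $c^P_t$ misses $S_+$ or $S_-$. By \eqref{e:not} and Theorem \ref{t:flow}(3), at a later time it lies in $S_-$ or in $S_+$. In the first case nearby solutions enter $S_-$ and stay there, so $P\notin\overline U$. In the second case it has a lobe in $S_+$, because $P\notin U$. Then $S$ is a plane, and by Lemma \ref{l:lobe}(3) and (1) nearby solutions have a lobe in $S_+$ at all later times. Again $P\notin\overline U$. This proves the claim.

\emph{Step 3. Keeping $2p$ crossings.} Let $\rho$ be the signed distance to $\g$, positive in $S_+$. For $P\in Z$, let $u^+$ and $u^-$ be the positive and negative parts of $\rho\circ c^P_t$. By Step 2 we can define
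$$
v^P_t=\frac{u^+}{\int_0^1u^+}-\frac{u^-}{\int_0^1u^-}.
$$
This function is nonzero and has mean zero. Let $F_t(P)$ be its orthogonal projection on $V$, which is continuous in $(t,P)$. We show that $F_t$ has a zero on $Z$ for every $t$.

If $P\in Z\cap\p B$, then $P$ changes sign at most $2p-2$ times, and hence so does $v_s^P$ for every $s\ge0$. By Theorem \ref{t:SH}, $F_s(P)\ne0$. Also $v_0^P$ has the sign of $P=\lambda+w$, so
$$
\langle F_0(P),w\rangle=\int_0^1v_0^PP\,d\theta>0.
$$
Thus on $Z\cap\p B$ the map $F_t$ is homotopic, within $V\setminus\{0\}$, to $P\mapsto w$.

Assume that $F_t$ has no zero on $Z$. By Borsuk's homotopy extension theorem and Tietze's theorem, there is a continuous map $F:B\to V$ with no zero on $Z$ and with $F(P)=w$ on $\p B$. Put $d(P)=\dist(P,Z)$ on $U$ and $d(P)=-\dist(P,Z)$ elsewhere. Then $(d,F):B\to\RR\oplus V$ is continuous and has no zero. On $\p B$ we have $w=0$ only at $P=\pm1$, where $d$ has the sign of $\lambda$. So the restriction of $(d,F)$ to $\p B$ is linearly homotopic to the inclusion, without zeros. This is impossible, since the inclusion of the unit sphere does not extend to a nonvanishing map of the ball.

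\emph{Step 4. The geodesic.} Choose $P_n\in Z$ with $F_n(P_n)=0$. By Theorems \ref{t:SH} and \ref{t:flow}(3), the curve $c^{P_n}_t$ changes side exactly $2p$ times for every $t\le n$. Lemma \ref{l:limit} gives a closed geodesic $c$ of index $q$ and length at most $L$, which is a $C^1$ limit of such curves.

By \eqref{e:not}, $c$ is transversal to $\g$, so it crosses $\g$ exactly $2p$ times. If $c$ is an $m$-fold cover, then $m$ divides both $p$ and $q$. Hence $c$ is prime. Finally, along a path of closed geodesics of constant length starting at $c$, the index is constant. By \eqref{e:not} the crossings stay transversal, so their number is constant too.
\end{proof}

We can now prove the quantitative form of Theorem \ref{t:bangert}.

\begin{theorem}\label{t:growth}
Every complete noncompact Riemannian surface of finite area satisfies
$$
\lim_{L\to\infty}\frac{N(L)}{L^2\log^2L}=\infty
\qquad\text{and}\qquad
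\int^\infty\frac{L\log L}{N(L)}\,dL<\infty .
$$
\end{theorem}

\begin{proof}
Both conclusions follow from exponential growth. So by Lemma \ref{l:exp} we may assume that $S$ is a plane, a cylinder or a M\"obius band. A M\"obius band is doubly covered by a cylinder, and paths of closed geodesics lift. Hence its function $N$ is at least half that of the cylinder. It remains to treat a plane or cylinder which satisfies Proposition \ref{p:alternative}(2).

For large $L$, let $J(L)$ be the set of integers $k$ with $2^{2k}\le L\le2^{4k}$. For $k\in J(L)$ put
$$
p_k=\frac{L}{8C_12^k},\qquad q_k=\frac{2^kL}{16m_k}.
$$
As $L\to\infty$, both $p_k$ and $q_k/L$ tend to infinity, uniformly in $k\in J(L)$. Take coprime integers $p\in(p_k/2,p_k]$ and $q\in(q_k/2,q_k]$. For the $k$-th band of Proposition \ref{p:alternative},
$$
qa+2pb+1\le\frac L4+\frac L4+1\le L<q\,\ell(\g).
$$
So Theorem \ref{t:satellite} applies, and different pairs $(p,q)$ give inequivalent prime geodesics of length at most $L$.

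For each $p$ there are at least $\varphi(p)\lfloor q_k/2p\rfloor\ge q_k\varphi(p)/4p$ choices of $q$, where $\varphi$ is Euler's function. The mean value of $\varphi(p)/p$ is $6/\pi^2$. Thus each $k$ gives at least $p_kq_k/C$ pairs, and $p_kq_k$ is a constant times $L^2/m_k$. The ranges of $p$ for different $k$ are disjoint. By the Cauchy--Schwarz inequality,
$$
N(L)\ge\frac{L^2}{C}\sum_{k\in J(L)}\frac1{m_k}\ge\frac{L^2\log^2L}{C\sum_{k\in J(L)}m_k}.
$$
Since $\sum_km_k\le\area(S)$, the last denominator tends to zero. This proves the first assertion. For the second,
$$
\int^\infty\frac{L\log L}{N(L)}\,dL\le C\sum_{k\ge1}m_k\int_{2^{2k}}^{2^{4k}}\frac{dL}{L\log L}=C\log2\sum_{k\ge1}m_k<\infty.\qedhere
$$
\end{proof}

The last theorem shows that the integral test cannot be improved.

\begin{theorem}\label{t:sharp}
Let $h:[0,\infty)\to[1,\infty)$ be nondecreasing, with $h(2t)/h(t)$ bounded. Let $S$ be the plane, the cylinder or the M\"obius band. Then $S$ has a complete metric of finite area with
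$$
N(L)=O\big(L^2\log L\cdot h(\log L)\big)
$$
if and only if $\int_0^\infty dt/h(t)<\infty$.
\end{theorem}

\begin{proof}
The condition is necessary by Theorem \ref{t:growth}. Suppose that it holds. Replacing $h$ by a comparable function, we may assume that it is smooth. It grows at most polynomially, so $h(\log x)\le C\sqrt x$ for $x\ge1$.

Choose a smooth function $\chi:[1,\infty)\to[0,1]$ which vanishes to infinite order at $1$, is positive elsewhere, and equals $1$ on $[2,\infty)$. Define a strictly decreasing function on $(0,1]$ by
$$
\nu(f)=\int_1^{1/f}\frac{\chi(u)\,u}{h(\log u)}\,du .
$$
Splitting the integral at $\sqrt x$ for the upper bound, and keeping only $[x/2,x]$ for the lower bound, we get
\begin{equation}\label{e:nu}
\nu(1/x)\le\frac{Cx^2}{h(\log x)}\quad(x\ge1),\qquad
\nu(1/x)\ge\frac{x^2}{C\,h(\log x)}\quad(x\ge4).
\end{equation}

On the half-cylinder $0<f\le1$, $\phi\in\RR/2\pi\ZZ$, consider the metric
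$$
\big((1-f^2)^{-1/2}+\nu(f)\big)^2df^2+f^2d\phi^2 .
$$
By \eqref{e:nu}, $\int_0^1\nu\,df=\infty$ and $\int_0^1f\nu\,df\le C\int_0^\infty dt/h(t)$. So the metric is complete and has finite area. In the coordinate $r=\arccos f$, it agrees to infinite order with the unit sphere along the equator $r=0$. Attaching a round hemisphere gives a plane. Doubling gives a cylinder, whose quotient by $(r,\phi)\mapsto(-r,\phi+\pi)$ is a M\"obius band.

Consider the plane or the cylinder. Meridians are not closed. Every geodesic other than a meridian or the equator has, for a suitable orientation, Clairaut constant $f^2\dot\phi=1/x$ with $x>1$. The number $x$ determines it up to rotation. It crosses the equator repeatedly, and each excursion into the half-cylinder has angle and length
$$
\Theta=\pi+2\int_1^x\frac{\nu(u/x)\,du}{u\sqrt{u^2-1}},\qquad
\Lambda=\pi+2\int_{1/x}^1\frac{f\,\nu(f)\,df}{\sqrt{f^2-x^{-2}}}.
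$$
The angle $\Theta$ is strictly increasing in $x$. By \eqref{e:nu},
$$
\Theta\le\pi+\pi\nu(1/x)\le\frac{Cx^2}{h(\log x)},\qquad
\Lambda\ge\pi+2\int_{1/x}^1\nu\,df\ge\frac{x}{C\,h(\log x)}.
$$
In particular $x\le C\Lambda^2$, and therefore $\Theta\le C\Lambda^2h(\log\Lambda)$.

Suppose that the geodesic closes with length at most $L$, after $p$ excursions into the half-cylinder and $q$ turns in $\phi$. Then $2\pi q=p(\Theta+\pi)$ in the plane, and $2\pi q=2p\Theta$ in the cylinder. So $(p,q)$ determines $x$, and hence the equivalence class. Since $p\Lambda\le L$, we have $p\le L$ and $q\le CL^2h(\log L)/p$. Summing over $p$,
$$
N(L)\le1+C\,L^2h(\log L)\sum_{p\le L}\frac1p=O\big(L^2\log L\cdot h(\log L)\big).
$$
On the M\"obius band $x$ still determines a geodesic up to rotation and orientation. A closed geodesic of length at most $L$ is covered by one of length at most $2L$ in the cylinder, so the same bound holds.
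\end{proof}

\begin{remark}
In these examples closed geodesics come in circles, as on a flat torus. Thus Theorem \ref{t:sharp} concerns the number of families. We do not know whether the same rates occur for metrics whose closed geodesics are all isolated.
\end{remark}

\end{document}
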